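\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dense}{dense}
\newcommand{\ud}{\overline{\dense}}
\numberwithin{equation}{section}

\begin{document}
\title[Hilbert transform along Lipschitz vector fields]{$L^p$ estimates for the Hilbert transform along Lipschitz vector fields}
\author{Claude}
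\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute exponent $p_0<2$ such that the Hilbert transform along a planar Lipschitz unit vector field, truncated at the scale set by the Lipschitz constant, is bounded on $L^p$ for $p_0<p<\infty$. For the lines $(t,u(x,y)t)$, no regularity in $x$ is needed. Only the case $p=2$, conjectured by Stein, was known before. The main step is a power gain in the restricted estimate on one frequency band. It comes from a bound on the lacunary order of the popular directions through a point, together with an exclusion principle for directional averages.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}
This paper concerns the Hilbert transform along the variable lines $t\mapsto(t,u(x,y)t)$ in $\R^2$. The slope $u:\R^2\to[-1,1]$ is measurable in $x$ and satisfies
\begin{equation}\label{lip}
|u(x,y)-u(x,y')|\le \kappa|y-y'|\qquad(x,y,y'\in\R).
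\end{equation}
We consider the operator
\begin{equation}\label{Hu}
\h_uf(x,y):=p.v.\int_{-1}^{1}f(x-t,y-u(x,y)t)\frac{dt}{t}
\end{equation}
and, for a Lipschitz field $v:\R^2\to S^1$, its geometric form
\[
\h^vf(z):=p.v.\int_{|t|\le (200\|v\|_{\rm Lip})^{-1}}f(z-tv(z))\frac{dt}{t}.
\]

\begin{thm}\label{t1}
There is an absolute constant $p_0\in(1,2)$ with the following property. If $u$ satisfies \eqref{lip} with $\kappa=1/100$, then
\[
\|\h_uf\|_p\le C_p\|f\|_p,\qquad p_0<p<\infty,
\]
where $C_p$ depends only on $p$.
\end{thm}

\begin{cor}\label{c1}
For every Lipschitz field $v:\R^2\to S^1$ and every $p\in(p_0,\infty)$, the operator $\h^v$ is bounded on $L^p(\R^2)$, with a bound depending only on $p$.
\end{cor}

\begin{rem}
The dilation $u(x,y)\mapsto A^{-1}u(x,Ay)$ preserves \eqref{lip}, so the normalization $|u|\le1$ is inessential. Our $p_0$ is effective but very close to $2$. We do not know whether Theorem \ref{t1} holds for all $p>1$, and we make no claim about the associated maximal operator.
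\end{rem}

\subsection{Historical background}
Stein conjectured that $\h^v$ is of weak type $(2,2)$. This is the singular integral counterpart of Zygmund's differentiation problem; see \cite{LL10,DP26}. Besicovitch sets show that H\"older continuity of an order below one would not suffice.

\vskip.1in
\underline{Straight lines}\ \ \
For real analytic fields, the maximal operator was treated by Bourgain \cite{B89} and the Hilbert transform by Stein and Street \cite{SS12}. Smooth fields with a curvature condition fall under \cite{CNSW99}. For measurable fields, Lacey and Li \cite{LL06} proved weak $L^2$ bounds, and $L^p$ bounds for $p>2$, on a single frequency annulus. In \cite{LL10} they proved a weak $L^2$ bound for a Kakeya type maximal function attached to a Lipschitz field. They also showed that a conjectural bound for this function below $L^2$ would give the $L^2$ boundedness of the Hilbert transform along $C^{1+\varepsilon}$ fields.

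When $u=u(x)$, Bateman \cite{B13} obtained the single annulus estimate for $p>1$, and Bateman and Thiele \cite{BT} the full estimate for $p>3/2$. Guo \cite{G17} extended this to fields that are constant on Lipschitz curves. Di Plinio, Guo, Thiele and Zorin-Kranich \cite{DGTZ} showed that, under \eqref{lip}, bounds for $\h_u$ follow from bounds on one frequency band. Stein's conjecture was recently proved by OpenAI \cite{OAI}, in the form of a strong $L^2$ estimate.

\vskip.1in
\underline{Curves}\ \ \
Much more is known in the presence of curvature. For $(t,u(x,y)[t]^\alpha)$ with $\alpha\ne1$ and Lipschitz $u$, the truncated maximal operator \cite{GHLR} and Hilbert transform \cite{DGTZ} are bounded for all $1<p<\infty$; see also \cite{LY22}. Polynomial curves with measurable coefficients depending on $x$ were treated by Lie \cite{L19}. Wan \cite{W22} obtained uniform bounds, again for all $1<p<\infty$, along $(P(t),u(x)t)$ when the polynomial $P$ has no linear term.

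\subsection{Motivations}
The problem behind \cite{W22} and the other curved results is the case $P(t)=t$, with $u$ depending on both variables. To our knowledge, no $L^p$ bound with $p\neq2$ was available there for general Lipschitz fields.

The difficulty can be seen on one frequency band. Test the operator on $\one_F$ against $\one_E$, where $|F|\ll|E|$, and put $\sigma=(|F|/|E|)^{1/2}$. The theorem of \cite{LL06} gives the bound $(|E||F|)^{1/2}$, which is sharp for measurable fields. The restricted estimate of \cite{OAI} improves it by the factor $(\log\frac1\sigma)^{-3}$, which suffices for $L^2$. To move the exponent one needs a power of $\sigma$, and this is what we prove.

\subsection{Outline of the proof and comments}
The usual density and size estimates remove all tiles except those lying below a \emph{popular} segment. This is a segment on a non-negligible part of which the field is nearly parallel to it. We must then show that a function supported on a small set cannot resonate with many popular directions at once. There are three steps.
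\begin{itemize}
\item After a tiny set is deleted from each popular segment, the popular slopes through any point form a set of lacunary order at most $c\log\frac1\sigma$, with $c$ as small as we wish (Lemma \ref{lorder}). This is the main use of \eqref{lip}.
\vskip.05in
\item We write a directional average as a random walk through the scales, and assign to each point and direction an \emph{efficiency}, which records the losses in Jensen's inequality along the walk. Two directions at distance $2^{-k}$ cannot both be efficient near the scale $2^k$. It follows that a set of lacunary order $m$ contains about $C^m$ efficient directions at most (Lemma \ref{lkey}).
\vskip.05in
\item Consequently the averages along most popular segments are small. This improves the size of the remaining trees by a power of $\sigma$ (Lemma \ref{lsize}).
\end{itemize}

We use as black boxes the reduction to one band from \cite{DGTZ} and the tile model and tile lemmas from \cite{LL06,B13}. We also use the covering argument of \cite{LL10}, which is reproved in the form we need. No result of \cite{OAI} is used, but the outer scheme is shared with that paper. There too the long scales are discarded at a logarithmic cost, and an oscillatory gain is extracted from the popular trees, by iterating an inequality for finite exponential sums. The three steps above replace that iteration. Lacunary sets of directions go back to \cite{NSW78,SS81}, and measuring their order by embedded binary trees is an idea of Bateman \cite{B09}.

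\vskip.1in
{\bf Organization of the paper}\ \
Section \ref{s2} reduces Theorem \ref{t1} to Theorem \ref{t2}, an estimate for a model sum. Section \ref{s3} contains the results on lacunary order. Theorem \ref{t2} is proved in Section \ref{s4}, except for Lemma \ref{lkey}, which is proved in Section \ref{s5}. Section \ref{s6} deduces Corollary \ref{c1}. The known results that we use are collected in the Appendix.

\vskip.1in
{\bf Notations}\ \
Points of $\R^2$ are written $z=(x,y)$, with dual variables $(\xi,\eta)$. We write $X\lesssim Y$ if $X\le CY$ with an absolute constant $C$, and $X\sim Y$ if also $Y\lesssim X$. The uncentered Hardy--Littlewood operator on $\R$ is $\M$, and $\M^{(2)}$ is the same operator acting in $y$. For an interval or parallelogram $R$, the set $CR$ is its concentric dilate. For a kernel $k$ on $\R$ and a slope $a$ we put $k*_ag(z)=\int k(t)g(z-t(1,a))\,dt$.

\section{The reduction of Theorem \ref{t1}}\label{s2}
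If $\kappa|t|\le1/2$, the map $y\mapsto y-tu(x,y)$ is bi-Lipschitz, and so
\begin{equation}\label{single}
\|g(z-t(1,u(z)))\|_{L^p_z}\le2\|g\|_p,\qquad1\le p\le\infty.
\end{equation}

\subsection{First reduction: one frequency band}
Let $\psi$ be the square of a smooth real function, supported in $[0.98,1.04]$ and equal to $1$ on $[0.99,1.03]$. Let $\Pi$ be the multiplier with symbol $\psi(\eta)$. From now on $\kappa>0$ is arbitrary, and $\h$ denotes the operator \eqref{Hu} with the integral taken over $|t|\le(100\kappa)^{-1}$.

By Theorem \ref{tDGTZ}, complex conjugation and an isotropic dilation, it suffices to bound $\h\Pi$ on $L^{p_1}$ for one absolute $p_1<2$, uniformly in $\kappa$ and $u$. By Marcinkiewicz interpolation this follows, with $1/p_1=1/2+\epsilon/4$, from
\begin{equation}\label{restr}
|\langle\h\Pi\one_F,\one_E\rangle|\lesssim(|E||F|)^{1/2}\min\{1,|F|/|E|\}^{\epsilon/2}
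\end{equation}
for an absolute $\epsilon>0$ and all sets $E,F$ of finite positive measure.

\subsection{Second reduction: a model sum on a thin strip}
We use the discretization of \cite{LL06}, in the form given in \cite[Section 2]{B13}. A \emph{tile} is a parallelogram $s$ with two vertical sides of length $1$, together with a dyadic interval $\omega_s\subset[-2,2]$ of length at most $1$. Its projection $I_s$ on the $x$-axis is a dyadic interval of length $1/|\omega_s|$, and its slope is the center of $\omega_s$. The tiles with a given $\omega_s$ form a fixed partition of $\R^2$.

Let $\omega_{s,1}$ and $\omega_{s,2}$ be the right and left halves of $\omega_s$. Let $|z|_s$ be the norm of $z$ in the affine coordinates in which $s=[-\frac12,\frac12]^2$. The wave packets $\varphi_s$ satisfy, for every $A$,
\begin{equation}\label{packet}
|\varphi_s(z)|\le C_A|s|^{-\frac12}(1+|z|_s)^{-A},\qquad
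\supp\widehat{\varphi_s}\subset\{\eta\in\supp\psi,\ -\xi/\eta\in\tfrac12\omega_{s,1}\}.
\end{equation}
Put $\phi_s(z)=\int\varphi_s(z-|I_s|t(1,u(z)))\psi_0(t)\,dt$. Here $\psi_0$ is a Schwartz function whose spectrum is placed so that $\phi_s(z)=0$ unless $u(z)\in\omega_{s,2}$.

Let $\h^\infty$ be the untruncated version of $\h$. Up to an operator bounded on every $L^p$, $1<p<\infty$, the operator $\h^\infty\Pi$ is a finite linear combination of averages of model operators $f\mapsto\sum_s\langle f,\varphi_s\rangle\phi_s$. The averages are taken over conjugations by translations and by bounded shears $(x,y)\mapsto(x,y+cx)$. These maps preserve measure, the widths of vertical strips, and \eqref{lip}. For a finite set $\cS$ of tiles, define
\[
\Lambda_E(\cS):=\sum_{s\in\cS}|\langle\one_F,\varphi_s\rangle\langle\phi_s,\one_E\rangle|.
\]

\begin{thm}\label{t2}
There are absolute constants $\epsilon,\sigma_0\in(0,1/200)$ with the following property. Let $u$ satisfy \eqref{lip}, let $0<\sigma\le\sigma_0$, and let $E$ lie in a vertical strip of width $\sigma/\kappa$. Then, for every finite $\cS$,
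\[
\Lambda_E(\cS)\lesssim\sigma^{1+\epsilon}\,\m,\qquad\text{where }\ \m:=|E|+\sigma^{-2}|F|.
\]
\end{thm}

To deduce \eqref{restr}, take $\sigma=\min\{\sigma_0,(|F|/|E|)^{1/2}\}$ and cut the plane into vertical strips of width $\sigma/\kappa$. Let $E_i$ be the part of $E$ in the $i$-th strip, and $F_i$ the part of $F$ in that strip and its two neighbors. Since $\Pi$ acts only in $y$, for $z\in E_i$ we have
\[
|\h\Pi\one_F(z)-\h^\infty\Pi\one_{F_i}(z)|\le2\int_{\sigma\le\kappa|t|\le1/100}|\Pi\one_F(z-t(1,u(z)))|\frac{dt}{|t|}.
\]
By \eqref{single}, the right side has integral $\lesssim\log\frac1\sigma\cdot\min\{|F|,(|E||F|)^{1/2}\}$ over $E$, which is acceptable. So is the contribution of the $L^p$ bounded part of $\h^\infty\Pi$, by H\"older's inequality in $i$.

If $\sigma<\sigma_0$, Theorem \ref{t2} bounds the total of the model sums by
\[
\sigma^{1+\epsilon}\sum_i(|E_i|+\sigma^{-2}|F_i|)\lesssim\sigma^{\epsilon}(|E||F|)^{1/2}.
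\]
If $\sigma=\sigma_0$, we use Lemma \ref{ltiles}(d) and the Cauchy--Schwarz inequality instead. Thus Theorem \ref{t2} implies Theorem \ref{t1}.

\section{Auxiliary results on lacunary order}\label{s3}
A \emph{Cantor set of depth $0$} is a single real number. A \emph{Cantor set of depth $m+1$} is a union $A'\cup A''$ of two Cantor sets of depth $m$, its \emph{children}, such that
\[
\dist(A',A'')>1000\max\{\diam A',\diam A''\}.
\]
The \emph{order} $\ord A$ of a finite nonempty set $A\subset\R$ is the largest depth of a Cantor set contained in $A$. In particular, $\ord A=0$ only if $A$ is a point.

\begin{lemma}\label{lcantor}
{\rm(i)} If $\ord A\le m$ with $m\ge1$, there is $a^*\in A$ such that every nonempty $A'\subset A$ with $\dist(A',a^*)>1001\diam A'$ has order at most $m-1$.

{\rm(ii)} A subset of a Cantor set of depth $20h$ with at least $2^{10h}$ points has order at least $2h$.
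\end{lemma}
\begin{proof}
(i) We may assume $\ord A=m$. Let $A^*\subset A$ be a Cantor set of depth $m$ with the least diameter, and take $a^*\in A^*$. If $A'$ contained a Cantor set $A''$ of depth $m$, then $\diam A^*\le\diam A''\le\diam A'$. Hence $A^*\cup A''$ would be a Cantor set of depth $m+1$.

(ii) If a subset of a Cantor set of depth $m$ has order less than $g$, then its part in one of the two children is empty or has order less than $g-1$. By induction it has at most $\sum_{i<g}\binom mi$ points. Finally, $\sum_{i<2h}\binom{20h}i\le(10e)^{2h}<2^{10h}$.
\end{proof}

Fix two dyadic grids on $\R$ such that every interval $J$ lies in a grid interval of length at most $6|J|$. A \emph{segment} $\gamma$ consists of an affine function $\ell_\gamma$ with slope $a_\gamma\in[-2,2]$ and a grid interval $I_\gamma$ with $\kappa|I_\gamma|\le1/100$. Given $\Theta\ge2$, put
\[
U_\gamma(c):=|u(c,\ell_\gamma(c))-a_\gamma|,\qquad R_\gamma:=\{(x,y):x\in I_\gamma,\ |y-\ell_\gamma(x)|<\Theta\}.
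\]
We call $\gamma$ \emph{$\Theta$-popular} if
\[
|\{c\in I_\gamma:U_\gamma(c)\le\Theta/|I_\gamma|\}|\ge|I_\gamma|/\Theta.
\]
The point of the next lemma is that $L$ can be arbitrarily large.

\begin{lemma}\label{lorder}
For every $L\ge1$ there is $C_L$ with the following property. Let $h\ge C_L\log\Theta$ be an integer. Then one can attach to every $\Theta$-popular segment $\gamma$ a set $X_\gamma\subset I_\gamma$ with $|X_\gamma|\le2^{-Lh}|I_\gamma|$, so that the following holds. Let $(x,y)\in\R^2$, and let $\mathcal G$ be a finite nonempty family of $\Theta$-popular segments from the same grid such that
\begin{equation}\label{sep}
(x,y)\in R_\gamma,\quad x\notin X_\gamma,\quad|a_\gamma-a_{\gamma'}|\ge\frac{1000\,\Theta}{\min\{|I_\gamma|,|I_{\gamma'}|\}}\qquad(\gamma,\gamma'\in\mathcal G,\ \gamma\ne\gamma').
\end{equation}
Then $\ord\{a_\gamma:\gamma\in\mathcal G\}<20h$.
\end{lemma}
\begin{proof}
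Put $\iota=2^{-2L-5}$, $d_l=(1-\iota)^l$ and $l_0=\lfloor\iota^{-1}\log\Theta\rfloor$, so that $d_{l_0+1}<1/\Theta$. Choose $C_L$ so that $h\ge2l_0+2$. All intervals below belong to the grid under consideration.

\vskip.05in
{\bf Definition of $X_\gamma$.} Let $J\subset I_\gamma$, $k\in\Z$ and $0\le l\le l_0$. Call $(J,k)$ an \emph{$l$-event} if
\begin{align}
|J\cap\{2^{k-2}<U_\gamma\le2^{k+2}\}|&\ge(1-\iota)d_l|J|,\label{ev1}\\
|J'\cap\{U_\gamma\le2^{k+2}\}|&\le d_l|J'|\qquad\text{whenever }J\subset J'\subset I_\gamma.\label{ev2}
\end{align}
A \emph{chain} is a sequence of $l_i$-events $(J_i,k_i)$, $1\le i\le h$, with
\[
J_1\supset\dots\supset J_h,\qquad l_1\ge\dots\ge l_h,\qquad k_{i+1}\ge k_i+8.
\]
Let $X_\gamma$ be the union of the last intervals $J_h$ of all chains.

\vskip.05in
{\bf The measure of $X_\gamma$.} Let $(J,k)$ be an $l$-event. We claim that
\begin{equation}\label{switch}
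\Big|\bigcup\{J'\subset J:\ (J',k')\text{ is an $l$-event for some $k'$ with }|k'-k|\ge4\}\Big|\le2\iota|J|.
\end{equation}
Take the union of those sets $J\cap\{U_\gamma\le2^{k'+2}\}$, $k'\in\Z$, which have measure at most $d_l|J|$, and remove $\{2^{k-2}<U_\gamma\le2^{k+2}\}$ from it. By \eqref{ev1} and \eqref{ev2}, what remains has measure at most $\iota d_l|J|$, and it has density at least $(1-\iota)d_l$ in every $J'$ occurring in \eqref{switch}. Summing over the maximal $J'$ proves the claim.

Fix the sequence $(l_i)$, for which there are at most $4^h$ choices. We define families $\mathcal J_i$ of disjoint labeled intervals, starting from $\mathcal J_0=\{I_\gamma\}$. Inside each $J\in\mathcal J_{i-1}$, take the maximal $J'$ for which some $(J',k')$ is an $l_i$-event. When $i\ge2$ and $l_i=l_{i-1}$, we only allow values $k'$ that differ from the label of $J$ by at least $4$. Label $J'$ by one such $k'$. These intervals form $\mathcal J_i$.

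For a chain with the given $(l_i)$, each $J_i$ lies in a member of $\mathcal J_i$. This follows by induction, because one of $k_{i-1},k_i$ differs from any given label by at least $4$. Moreover $l_i=l_{i-1}$ for at least $h-1-l_0\ge h/2$ indices $i\geq2$. Hence \eqref{switch} gives
\[
|X_\gamma|\le4^h(2\iota)^{h/2}|I_\gamma|=2^{-Lh}|I_\gamma|.
\]

\vskip.05in
{\bf The bound on the order.} Identify the segments of $\mathcal G$ with their slopes, and suppose that they contain a Cantor set of depth $20h$. By the Erd\H os--Szekeres theorem, $|I_\gamma|$ is a monotone function of $a_\gamma$ on a subset with $2^{10h}$ points. By Lemma \ref{lcantor}(ii), this subset contains a Cantor set of depth $2h$. Call this set and its descendants \emph{nodes}.

All the intervals $I_\gamma$ contain $x$, so they are nested. We can therefore name the children $A^-,A^+$ of each node $A$ so that $I_\gamma\supset I_{\gamma'}$ for all $\gamma\in A^-$ and $\gamma'\in A^+$.

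For a node $A$, let $\mathcal I(A)$ be the set of intervals that contain the shortest $I_\gamma$, $\gamma\in A$, and lie in the longest one. Put $\theta_A=\Theta/|I_\gamma|$ if $A=\{\gamma\}$, and $\theta_A=4\diam A$ otherwise. Define
\[
G_A:=\bigcup_{\gamma\in A}\{c\in\R:U_\gamma(c)\le\theta_A\},\qquad d(A):=\max_{J\in\mathcal I(A)}\frac{|J\cap G_A|}{|J|}.
\]
By \eqref{sep} and the definition of a Cantor set, $\theta_{A^\pm}\le\diam A/250$. Hence $1/\Theta\le d(A^\pm)\le d(A)\le1$, the first inequality being due to popularity. Define $l(A)\in[0,l_0]$ by $d_{l(A)+1}<d(A)\le d_{l(A)}$.

Descend from the largest node, passing from $A$ to $A^-$ if $l(A^+)=l(A)$, and to $A^+$ otherwise. The second alternative occurs at most $l_0\le h$ times. We arrive at a segment $\gamma$ and at nodes $A_1\subsetneq\dots\subsetneq A_h$ such that
\[
\gamma\in A_i^-,\qquad A_i\subset A_{i+1}^-,\qquad l(A_i^+)=l(A_i)=:l_i.
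\]
Let $J_i\in\mathcal I(A_i^+)$ attain $d(A_i^+)$, and let $2^{k_i}\le\diam A_i<2^{k_i+1}$. Then $I_\gamma\supset J_1\supset\dots\supset J_h\ni x$, the $l_i$ do not increase, and $k_{i+1}\ge k_i+8$.

It remains to check that $(J_i,k_i)$ is an $l_i$-event for $\gamma$. Condition \eqref{ev2} holds because $\{U_\gamma\le2^{k_i+2}\}\subset G_{A_i}$ and every interval between $J_i$ and $I_\gamma$ belongs to $\mathcal I(A_i)$. For \eqref{ev1}, let $c\in J_i\cap G_{A_i^+}$, and choose $\gamma'\in A_i^+$ with $U_{\gamma'}(c)\le\diam A_i/250$. By \eqref{lip} and \eqref{sep},
\[
|u(c,\ell_\gamma(c))-u(c,\ell_{\gamma'}(c))|\le\kappa\,(2\Theta+|J_i|\diam A_i)\le\diam A_i/50.
\]
Also $0.99\diam A_i\le|a_\gamma-a_{\gamma'}|\le\diam A_i$. Hence $0.9\diam A_i\le U_\gamma(c)\le1.1\diam A_i$, and \eqref{ev1} follows. We have found a chain, so $x\in X_\gamma$, contrary to \eqref{sep}.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s4}
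\subsection{Amplitudes and efficiencies}\label{s41}
Fix an even Schwartz function $\Phi\ge0$ with $\int\Phi=1$ and $\supp\widehat\Phi\subset[-1,1]$. Put $\Upsilon(t)=\Phi(t)\tanh t$, so that $\widehat\Upsilon$ has a simple zero at the origin. Let $m_k(\zeta)=\prod_{j=1}^k\widehat\Phi(2^j\zeta)$, with $m_0=1$. The functions $m_k(2^{-k}\cdot)$ have uniformly bounded derivatives of each order. Hence we can fix an integer $n\ge10$ such that
\begin{equation}\label{div}
m_k(\zeta)\ge\tfrac12\ \text{ for }|\zeta|\le2^{-k-n+6},\qquad\widehat\Upsilon(\zeta)\ne0\ \text{ for }0<|\zeta|\le2^{-n+6}.
\end{equation}
Define the absolute constants
\[
N=24n+9,\qquad\nu=\frac1{100N},\qquad r=\frac2{2-\nu},\qquad M=1+\frac{30}\nu,
\]
and the parameters
\[
\Gamma=\sigma^{-\nu},\qquad\alpha=\sigma^{1-3\nu},\qquad\tau=\sigma^{1+10\nu},\qquad\lambda=\sigma^{15\nu},\qquad\beta=\sigma^{10}.
\]
Note that $\Gamma^{1-M}=\beta^3$ and $\Gamma^{1-M/2}\le\beta$. We always assume that $\sigma$ is small. The constant $\epsilon$ is chosen in Section \ref{s42}, and no constant in this subsection or in Section \ref{s5} depends on it.

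Let $\rho(t)=c_M(1+|t|)^{-M}$ with $\int\rho=1$, and let $\mu=\rho*\Phi$. We write $\rho_k(t)=2^{-k}\rho(2^{-k}t)$, and define $\Phi_k,\Upsilon_k,\mu_k$ in the same way. For $k\ge0$ and $|a|\le2$, set
\[
w_k^a(x,y):=(\rho_0*\dots*\rho_k)(x)\,\mathsf v(y-ax),\qquad\mathsf v(y):=\Gamma^{-1}(1+|y|/\Gamma)^{-2}.
\]
Thus $w_k^a=\rho_k*_aw_{k-1}^a$.

We have $\rho_0*\dots*\rho_k\sim\rho_k$. Indeed, after rescaling the left side is the density of $\sum_{i=0}^k2^{-i}\xi_i$, where the $\xi_i$ are independent with density $\rho$. The lower bound holds because the terms with $i\ge1$ have a bounded sum with probability at least $1/2$. For the upper bound, note that the density is bounded. Moreover, if the sum equals $x$, then $|\xi_i|\ge2^{i/2}|x|/4$ for some $i$, and this event contributes at most $2^i\rho(2^{i/2}x/4)$ to the density at $x$.

It follows that $w_{k+1}^a\sim w_k^a$ and that, for $g\ge0$ and $|y'|\le1$,
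\begin{equation}\label{harnack}
w_k^a*g\,(z+t(1,a)+(0,y'))\lesssim(1+2^{-k}|t|)^M\,w_k^a*g\,(z).
\end{equation}

Let $f$ be obtained from $\one_F$ by a smooth multiplier in $\eta$ which is supported in $[\frac12,2]$ and equals $1$ on $\supp\psi$. Then $|f|\lesssim1$ and $\langle\one_F,\varphi_s\rangle=\langle f,\varphi_s\rangle$. Put $f_0^a=f$ and, for $k\ge1$,
\[
f_k^a:=\Phi_k*_af_{k-1}^a,\qquad g_k^a:=\Upsilon_k*_af_{k-1}^a.
\]
The \emph{amplitude} is $B_k^a:=w_k^a*|f_k^a|^r$. For $k\ge1$ we also put
\[
\widetilde B_k^a:=\mu_k*_aB_{k-1}^a,\qquad
\Delta_k^a:=\widetilde B_k^a-B_k^a=w_k^a*\big(\Phi_k*_a|f_{k-1}^a|^r-|f_k^a|^r\big).
\]
The last bracket is nonnegative by Jensen's inequality. So \eqref{harnack} applies to $\Delta_k^a$ as well as to $B_k^a$. Since $\Phi_k*_aw_k^a\sim w_{k-1}^a$,
\begin{equation}\label{tilde}
\widetilde B_k^a\sim B_{k-1}^a.
\end{equation}

The defect $\Delta_k^a$ controls the oscillation at the scale $2^k$:
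\begin{equation}\label{convex}
w_k^a*|g_k^a|^r\lesssim(\Delta_k^a)^{r/2}(\widetilde B_k^a)^{1-r/2}.
\end{equation}
To see this, put $Z=f_k^a(z)$ and $Z_t=f_{k-1}^a(z-t(1,a))$. Taylor's formula gives
\[
|Z_t|^r-|Z|^r-r|Z|^{r-2}{\rm Re}\big(\overline Z(Z_t-Z)\big)\gtrsim|Z_t-Z|^2(|Z_t|+|Z|)^{r-2},
\]
and the linear term has integral zero against $\Phi_k(t)\,dt$. Since $\int\Upsilon=0$ and $|\Upsilon|\le\Phi$, H\"older's inequality yields
\[
|g_k^a(z)|^r\le\int|Z_t-Z|^r\Phi_k\,dt\lesssim\Big(\int|Z_t|^r\Phi_k\,dt-|Z|^r\Big)^{r/2}\Big(\int|Z_t|^r\Phi_k\,dt\Big)^{1-r/2}.
\]
Convolving with $w_k^a$ and using H\"older's inequality again, we obtain \eqref{convex}.

Let $b$ be the convolution of $\one_F$ with $(1+|x|)^{-2}\mathsf v(y)$. Its values at points within distance $1$ are comparable, and
\begin{equation}\label{b}
B_0^a\lesssim b\lesssim1,\qquad\|b\|_1+\|b\|_2^2\lesssim|F|.
\end{equation}

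Let $t_1,t_2,\dots$ be independent random variables with densities $\mu_1,\mu_2,\dots$, and let $T_j=t_1+\dots+t_j$. By Minkowski's inequality,
\begin{equation}\label{moment}
\E(1+2^{-j}|T_j|)^{M/2}\lesssim1.
\end{equation}
Put $e_k^a=B_k^a/\widetilde B_k^a$ where $B_k^a\ge\beta$, and $e_k^a=0$ elsewhere. The \emph{efficiency} of the direction $a$ at $z$, up to the scale $2^K$, is
\[
\mathcal E_K^a(z):=\E\prod_{j=1}^Ke_j^a(z+T_j(1,a))\in[0,1].
\]
Since $e_k^a\le1$, we have $(B_k^a-\beta)_+\le e_k^a\cdot\mu_k*_a(B_{k-1}^a-\beta)_+$. Iterate this from $k=K$ down to $k=1$, integrate over a set $P$, and translate the variable by $T_K(1,a)$. With \eqref{b} this gives
\begin{equation}\label{flow}
\int_P(B_K^a-\beta)_+\lesssim\int b(z)\min\big\{\mathcal E_K^a(z),\ \mathbb P(z+T_K(1,a)\in P)\big\}\,dz.
\end{equation}

The proof of the next lemma is postponed to Section \ref{s5}.

\begin{lemma}\label{lkey}
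There is an absolute constant $C_*\ge2$ with the following property. Let $z\in\R^2$, let $A\subset[-2,2]$ be finite and nonempty, and let $K(a)\ge1$ be integers such that
\begin{equation}\label{sepK}
|a-a'|\ge2^{2n+2}\,2^{-\min\{K(a),K(a')\}}\qquad(a,a'\in A,\ a\ne a').
\end{equation}
If $\mathcal E_{K(a)}^a(z)>\lambda$ for every $a\in A$, then $\sharp A\le5\,C_*^{\ord A}\lambda^{-N}$.
\end{lemma}

\subsection{The exceptional set}\label{s42}
Let $h=\lfloor\nu\log\frac1\sigma/(20\log C_*)\rfloor$, so that $C_*^{20h}\le\sigma^{-\nu}$. Fix an absolute $L$ such that $2^{-Lh}\le\beta^2$ for small $\sigma$. Put
\[
S=\sigma^{-2\epsilon},\qquad\Theta=S^4,
\]
where $0<\epsilon\le\nu/20$ is an absolute constant so small that $C_L\log\Theta\le h$ for small $\sigma$. From now on ``popular'' means $\Theta$-popular, and $X_\gamma$ is the set given by Lemma \ref{lorder}.

For a popular segment $\gamma$, put $b_\gamma(x)=b(x,\ell_\gamma(x))\one_{I_\gamma}(x)$ and
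\[
Z_\gamma:=\{\M b_\gamma>\alpha\}\cup\{\M\one_{X_\gamma}>\beta\}.
\]
Call a triple $(\gamma,x_0,K)$, with $K\ge1$ an integer, \emph{large} if
\[
x_0\notin Z_\gamma,\qquad(x_0-\Gamma2^K,x_0+\Gamma2^K)\subset I_\gamma,\qquad B_K^{a_\gamma}(x_0,\ell_\gamma(x_0))>\tau.
\]
To such a triple we attach the parallelograms
\[
P=\{|x-x_0|<2^K,\ |y-\ell_\gamma(x)|<1\},\qquad P^*=\{|x-x_0|<\Gamma2^K,\ |y-\ell_\gamma(x)|<1\}.
\]
Let $\Omega$ be the union of $\{b>\tau\}$ and of the parallelograms $P$ of all large triples.

\begin{lemma}\label{lomega}
$|\Omega|\lesssim\sigma^{-3/2}|F|$.
\end{lemma}
\begin{proof}
The set $\{b>\tau\}$ is handled by \eqref{b}. It remains to bound the union of finitely many $P$. Go through them in order of decreasing $K$. Keep $P'$, with slope $a'$ and scale $K'$, unless some $P$ already kept, with slope $a$, satisfies
\[
P^*\cap P'^*\ne\varnothing\quad\text{and}\quad|a-a'|<2^{2n+2-K'}.
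\]
In that case $P'\subset C\Gamma P$. So the union has measure $\lesssim\Gamma^2\sum_{\rm kept}|P|$.

Let $P$ come from $(\gamma,x_0,K)$, and put $a=a_\gamma$. By \eqref{harnack}, the left side of \eqref{flow} is $\gtrsim\tau|P|$. By \eqref{moment},
\[
\mathbb P(z+T_K(1,a)\in P)\lesssim(1+2^{-K}|x-x_0|)^{-M/2}\,\one_{|y-\ell_\gamma(x)|<1}.
\]
So the complement of $P^*$ contributes $\lesssim\beta|P|$ to the right side of \eqref{flow}. Since $x_0\notin Z_\gamma$, the points with $x\in X_\gamma$ contribute $\lesssim\beta|P|$ as well. For the same reason, the points of $P^*$ with $\mathcal E_K^a\le\lambda$ contribute $\lesssim\lambda\Gamma\alpha|P|=\sigma^\nu\tau|P|$. All these terms can be absorbed, and therefore
\begin{equation}\label{YP}
\tau|P|\lesssim\int_{Y_P}b,\qquad Y_P:=\{z\in P^*:x\notin X_\gamma,\ \mathcal E_K^a(z)>\lambda\}.
\end{equation}

Fix $z$ and one of the two grids, and consider the kept $P$ from that grid with $z\in Y_P$. Their slopes satisfy \eqref{sepK}, by the selection rule. Their segments satisfy \eqref{sep}, because $|I_\gamma|\ge\Gamma2^K$ and $\Gamma\ge1000\,\Theta$. By Lemmas \ref{lorder} and \ref{lkey}, there are at most $5\sigma^{-\nu}\lambda^{-N}$ of them. Summing \eqref{YP}, we get
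\[
\Gamma^2\sum_{\rm kept}|P|\lesssim\Gamma^2\tau^{-1}\sigma^{-\nu}\lambda^{-N}|F|=\sigma^{-1-13\nu-15\nu N}|F|\le\sigma^{-3/2}|F|.\qedhere
\]
\end{proof}

Call a popular segment $\gamma$ \emph{good} if
\[
\int_{R_\gamma}b\le\sigma^{1-\nu}|I_\gamma|\quad\text{and}\quad|\Omega\cap R_\gamma|\le\sigma^{2\nu}|I_\gamma|.
\]
Let $\mathcal B$ be the union of the $R_\gamma$ over the popular segments that are not good. By Lemma \ref{lLL}, \eqref{b} and Lemma \ref{lomega},
\begin{equation}\label{bad}
|\mathcal B|\lesssim\Theta^3\big(\sigma^{2\nu-2}|F|+\sigma^{-4\nu}|\Omega|\big)\lesssim\Theta^3\sigma^{2\nu}\m.
\end{equation}
For a good segment $\gamma$, let $W_\gamma$ be the union of $Z_\gamma$ and of the set of $x\in I_\gamma$ such that $\{x\}\times(\ell_\gamma(x)-1,\ell_\gamma(x)+1)\subset\Omega$. We have $\int b_\gamma\lesssim\int_{R_\gamma}b$ and $|X_\gamma|\le\beta^2|I_\gamma|$. So the weak type $(1,1)$ inequality gives
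\begin{equation}\label{W}
|W_\gamma|\lesssim\sigma^{2\nu}|I_\gamma|.
\end{equation}

\subsection{The improved size estimate}
Put $E'=E\cap\mathcal B$ and $E''=E\setminus\mathcal B$. Density and size are defined in the Appendix. In this subsection densities are taken with respect to $E''$.

\begin{lemma}\label{lsize}
Let $R$ be a tile with $\dense(R)>1/S$. There is a set $W\subset\R$ with $|W|\lesssim S\sigma^{2\nu}|I_R|$ such that the family $\T'$ of all tiles $s$ with
\[
s\subset110R,\qquad\omega_R\subset\omega_s,\qquad|I_s\cap W|\le|I_s|/2
\]
satisfies $\size(\T')\lesssim\sigma^{1+\nu}$.
\end{lemma}
\begin{proof}
{\bf A good segment.} Let $\ell$ be the central line of $R$ and $a$ its slope. Choose a grid interval $I\supset3SI_R$ with $|I|\le18S|I_R|$. Since $E$ lies in a strip of width $\sigma/\kappa$, we have $\dense(R)\lesssim\sigma/(\kappa|I_R|)$. Hence $\kappa|I|\lesssim S^2\sigma$, and $\gamma=(\ell,I)$ is a segment.

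The complement of $SR$ contributes $O(S^{-98})$ to $\dense(R)$. So $E''\cap u^{-1}(\omega_R)\cap SR$ has measure at least $|R|/(2S)$. At the abscissa $c$ of any point of this set,
\[
U_\gamma(c)\le|I_R|^{-1}+\kappa S\le\Theta/|I|.
\]
This inequality therefore holds on a subset of $I$ of measure at least $|I_R|/(2S^2)\ge|I|/\Theta$, and $\gamma$ is popular. Since $R_\gamma$ meets $E''$, the segment $\gamma$ is good. We take $W=W_\gamma$, which has the required measure by \eqref{W}.

We now drop the superscript $a$ and regard $B_j,\widetilde B_j,\Delta_j$ as functions of $x$, evaluated at $(x,\ell(x))$. Let $K_0$ be the largest integer $K\ge1$ with $\Gamma2^K\le S|I_R|$, and let $K_0=0$ if there is none. If $x\in SI_R\setminus W$, then no triple $(\gamma,x,K)$ is large, and $b(x,\ell(x))\lesssim\tau$. Thus
\begin{equation}\label{small}
B_j(x)\lesssim\tau\qquad(x\in SI_R\setminus W,\ 0\le j\le K_0).
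\end{equation}
The measure of $W$ is much smaller than both $2^{K_0}$ and $S|I_R|$. So \eqref{harnack} gives
\begin{equation}\label{smalltop}
B_{K_0}(x)\lesssim\tau\qquad\text{for all }x\in SI_R.
\end{equation}

\vskip.05in
{\bf Single coefficients.} Let $s\in\T'$ with $|I_s|=2^k$, and put $j(s)=\max\{0,k-n\}$. On the spectrum of $\varphi_s$ we have $|\xi+a\eta|\le2^{-k+1}$. For $0\le j\le j(s)$, \eqref{div} allows us to divide there by $m_j(\xi+a\eta)$. Thus $\langle f,\varphi_s\rangle=\langle f_j,\widetilde\varphi\rangle$, where $\widetilde\varphi$ has the decay in \eqref{packet}. By Jensen's inequality,
\begin{equation}\label{coef}
|s|^{-r/2}|\langle f,\varphi_s\rangle|^r\le C_A|s|^{-1}\int(1+|z|_s)^{-A}|f_j(z)|^r\,dz.
\end{equation}
If $j(s)\le K_0$, take $j=j(s)$. Since $(1+|y|)^{-2}\le\Gamma\mathsf v(y)$, the right side is $\lesssim\Gamma B_j(x)$ for every $x\in I_s$, hence $\lesssim\Gamma\tau$ by \eqref{small}.

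If $j(s)>K_0$, take $j=K_0$. Cutting $SI_R$ into intervals of length about $2^{K_0}$ and using \eqref{smalltop}, we see that $SI_R\times\R$ contributes $\lesssim\Gamma\tau$. The rest contributes $\lesssim S^{2-A}\le\tau$, for $A=2+1/\epsilon$. In both cases
\begin{equation}\label{one}
|\langle f,\varphi_s\rangle|^2\lesssim\Gamma^2\tau^{2-\nu}|s|.
\end{equation}

Call $s\in\T'$ \emph{regular} if $\omega_R\subset\omega_{s,2}$ and $1\le j(s)\le K_0$. Then $2^{-k-4}\le|\xi+a\eta|\le2^{-k+1}$ on the spectrum of $\varphi_s$. By \eqref{div}, the inequality \eqref{coef} holds with $g_{j(s)}$ in place of $f_j$. Apply \eqref{convex}, \eqref{tilde} and \eqref{small} at the points of $I_s\setminus W$, and integrate over them. This gives
\begin{equation}\label{reg}
|\langle f,\varphi_s\rangle|^2\lesssim\Gamma^2\tau^{1-\nu}\int_{I_s}\Delta_{j(s)}(x)\,dx.
\end{equation}

\vskip.05in
{\bf Summation over the scales.} Let $J=I_s$ and $j_0=j(s)$ for a regular tile $s$. Put $\chi_{j_0}=\one_J$ and $\chi_{j-1}=\mu_j*\chi_j$. The sum $t_{j+1}+\dots+t_{j_0}$ is symmetric, and it is at most $|J|/2$ in modulus with probability $\gtrsim1$. Hence $\chi_j\gtrsim\one_J$. Also, by \eqref{moment}, $\chi_0(x)\lesssim(1+2^{-j_0}\dist(x,J))^{-M/2}$. Since
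\[
\int\Delta_j\chi_j=\int B_{j-1}\chi_{j-1}-\int B_j\chi_j,
\]
we obtain
\begin{equation}\label{tele}
\sum_{j=1}^{j_0}\int_J\Delta_j\lesssim\int B_0\chi_0\lesssim\Big(\inf_J\M b_\gamma+\Gamma^{1-M/2}\Big)|J|\lesssim\alpha|J|.
\end{equation}
Here we used \eqref{b}, the inequality $\dist(J,\R\setminus I)\ge\Gamma2^{j_0}$, and $J\not\subset Z_\gamma$.

Finally, let $\T\subset\T'$ be a $1$-tree with top $s_\T$. Let $\omega$ be the smallest dyadic interval containing $\omega_R\cup\omega_{s_\T}$. Every $s\in\T$ with $\omega_s\ne\omega$ satisfies $\omega_R\subset\omega\subset\omega_{s,2}$. So all tiles of $\T$ are regular, apart from those of $O(\log\Gamma)$ different lengths.

All intervals $I_s$, $s\in\T$, lie in $10I_{s_\T}$, and each of them carries $O(1)$ tiles of $\T'$. We use \eqref{one} for the exceptional lengths. For the regular tiles we use \eqref{reg}, and then \eqref{tele} on their maximal intervals. The result is
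\[
\frac1{|s_\T|}\sum_{s\in\T}|\langle\one_F,\varphi_s\rangle|^2\lesssim\Gamma^2\tau^{1-\nu}(\alpha+\tau\log\Gamma)\lesssim\sigma^{2+4\nu-10\nu^2}\le\sigma^{2+2\nu}.\qedhere
\]
\end{proof}

\subsection{End of the proof}
By Lemma \ref{ltiles}(d) and \eqref{bad},
\[
\Lambda_{E'}(\cS)\lesssim(|\mathcal B||F|)^{1/2}\lesssim S^6\sigma^{1+\nu}\m.
\]
We turn to $\Lambda_{E''}$. The tiles with $\ud(s)\le1/S$ contribute $\lesssim S^{-1/2}\sigma\m$, again by Lemma \ref{ltiles}(d). By Lemma \ref{ltiles}(c), at the cost $|F|/(S\sigma)\le S^{-1}\sigma\m$ we may assume that the remaining tiles have size at most $S\sigma$. By Lemma \ref{ltiles}(a), they split into families $\T_R$ with $\dense(R)>1/S$ and $\sum_R|R|\lesssim S\m$.

Fix $R$, and let $W$ and $\T'$ be as in Lemma \ref{lsize}. The intervals of the tiles in $\T_R\setminus\T'$ cover a set of measure at most $2|W|$. Hence Lemma \ref{ltiles}(b) gives
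\[
\Lambda_{E''}(\T_R)\lesssim\sigma^{1+\nu}|R|+S\sigma|W|\lesssim S^2\sigma^{1+\nu}|R|.
\]
Summing over $R$ and collecting the terms, we conclude that
\[
\Lambda_E(\cS)\lesssim(S^6\sigma^\nu+S^{-1/2})\,\sigma\m\lesssim\sigma^{1+\epsilon}\m.
\]
This proves Theorem \ref{t2}, given Lemma \ref{lkey}.

\section{Proof of Lemma \ref{lkey}}\label{s5}
Suppose that $B_j^a(z)<\beta^2$ for some $a\in A$ and some $1\le j\le K(a)$. By \eqref{harnack}, $e_j^a(z+T_j(1,a))$ vanishes unless $(1+2^{-j}|T_j|)^M\gtrsim1/\beta$. Then \eqref{moment} gives $\mathcal E_{K(a)}^a(z)\lesssim\beta^{1/2}$, contrary to the hypothesis. Therefore
\begin{equation}\label{nondeg}
B_j^a(z)\ge\beta^2\qquad(a\in A,\ 1\le j\le K(a)).
\end{equation}
Put $q_j(a)=\Delta_j^a(z)/B_j^a(z)$ for $1\le j\le K(a)$, and $q_j(a)=0$ for all other $j$. By \eqref{harnack}, there is an absolute $c\in(0,1)$ such that, for $1\le j\le K(a)$ and $T\in\R$,
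\begin{equation}\label{ej}
e_j^a(z+T(1,a))\le\mathsf e_j(a,T):=\big(1+c(1+2^{-j}|T|)^{-2M}q_j(a)\big)^{-1}.
\end{equation}
The same formula gives $\mathsf e_j=1$ for $j>K(a)$. We write $Q_k(a)=\sum_{|j-k|\le2n}q_j(a)$.

\subsection{The exclusion principle}
\begin{lemma}\label{lexcl}
If $a,a'\in A$, $k>2n$ and $2^{-k-1}\le|a-a'|\le2^{-k+2}$, then
\[
Q_k(a)\gtrsim(1+Q_k(a'))^{-6n}.
\]
\end{lemma}
\begin{proof}
By \eqref{sepK}, both $K(a)$ and $K(a')$ are at least $k+2n$. Put $j=k-n$, $\zeta=\xi+a\eta$ and $\zeta'=\xi+a'\eta$. For $\frac14\le\eta\le4$ we have $2^{-k-3}\le|\zeta-\zeta'|\le2^{-k+4}$.

For such $\eta$, on the support of $m_{k+n}(\zeta')$ we have $2^{-k-4}\le|\zeta|\le2^{-k+5}$. By \eqref{div}, the symbol $\widehat\Upsilon(2^j\zeta)m_{j-1}(\zeta)$ defining $g_j^a$ is bounded away from zero there. Similarly, on the support of $m_{j-1}(\zeta)$ we have $|\zeta'|\le2^{-j+2}$, so that $m_{k-2n}(\zeta')\ge\frac12$. Dividing the symbols and inserting a smooth cutoff in $\eta$, we obtain
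\[
f_{k+n}^{a'}=\mathcal K_1*g_j^a,\qquad f_{j-1}^a=\mathcal K_2*f_{k-2n}^{a'},
\]
where $|\mathcal K_i(x,y)|\lesssim2^{-k}(1+2^{-k}|x|+|y-ax|)^{-2M}$. Since $w_k^a*|\mathcal K_i|\lesssim w_k^a$, Jensen's inequality gives $w_k^a*|\mathcal K_i*g|^r\lesssim w_k^a*|g|^r$.

The weights $w_k^a$ and $w_k^{a'}$ are comparable on $\{|x|\le\Gamma2^k\}$, because $\mathsf v$ has width $\Gamma$. Outside this set both have mass $\lesssim\Gamma^{1-M}=\beta^3$. All our functions are bounded, so at the point $z$ we get
\[
B_{k+n}^{a'}\lesssim w_j^a*|g_j^a|^r+\beta^3,\qquad\widetilde B_j^a\lesssim B_{j-1}^a\lesssim B_{k-2n}^{a'}+\beta^3.
\]
By \eqref{nondeg}, the two terms $\beta^3$ can be dropped. Using \eqref{convex} and $\Delta_j^a\le q_j(a)\widetilde B_j^a$, we find
\[
B_{k+n}^{a'}\lesssim q_j(a)^{r/2}\,\widetilde B_j^a\lesssim q_j(a)^{r/2}\,B_{k-2n}^{a'}.
\]
On the other hand, \eqref{tilde} gives $B_{i-1}^{a'}\lesssim(1+q_i(a'))B_i^{a'}$. Applying this $3n$ times,
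\[
B_{k-2n}^{a'}\lesssim(1+Q_k(a'))^{3n}B_{k+n}^{a'}.
\]
Hence $q_j(a)^{r/2}(1+Q_k(a'))^{3n}\gtrsim1$. The lemma follows since $r>1$.
\end{proof}

\subsection{Induction on the order}
For an integer $l\ge0$ and $T\in\R$, we now let $T_j=T+t_{l+1}+\dots+t_j$ denote the walk started from $T$ at time $l$, and we put
\[
\mathcal F_{l,T}(a):=\E\prod_{j>l}\mathsf e_j(a,T_j).
\]
We prove by induction on $m$ that, for all $l$ and $T$ and every $A'\subset A$ with $\ord A'\le m$,
\begin{equation}\label{ind}
\sum_{a\in A'}\mathcal F_{l,T}(a)^N\le C_*^m\big(1+(2^l+|T|)\diam A'\big).
\end{equation}
By \eqref{ej} we have $\mathcal E_{K(a)}^a(z)\le\mathcal F_{0,0}(a)$, so \eqref{ind} implies Lemma \ref{lkey}. The case $m=0$ is trivial.

Let $m\ge1$, and define $l'\ge l$ by $2^{l'}\le2^l+|T|<2^{l'+1}$. Put $D_j=1+2^{-j}|T_j|$. As in \eqref{moment}, $\E D_j^{M/2}\lesssim1$ for $j>l'$. We can cut $A'$ into $O(1+2^{l'}\diam A')$ sets of diameter less than $2^{-l'-2n-1}$. It is thus enough to treat one such set, still called $A'$, and to bound the sum in \eqref{ind} by $O(C_*^{m-1})$ with an implicit constant independent of $C_*$.

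Take $a^*\in A'$ from Lemma \ref{lcantor}(i). Its own contribution is at most $1$. Let
\[
A_k:=\{a\in A':2^{-k}\le|a-a^*|<2^{-k+1}\}.
\]
We consider only those $k$ for which $A_k\ne\varnothing$; they satisfy $k>l'+2n+1$. For $a\in A_k$, put
\[
Y(a):=\prod_{l<j\le k+2n}\mathsf e_j(a,T_j),\qquad V(a):=1+\sum_{l'<j\le k+2n}q_j(a),\qquad V_k:=\min_{a\in A_k}V(a).
\]
We have $Y(a)\le(1+c\sum_{l'<j\le k+2n}D_j^{-2M}q_j(a))^{-1}\le1$. By the convexity of $x\mapsto x^{-1/4}$,
\[
\E Y(a)\le\E Y(a)^{1/4}\lesssim V(a)^{-5/4}\Big(1+\sum_{l'<j\le k+2n}q_j(a)\,\E D_j^{M/2}\Big)\lesssim V_k^{-1/4}.
\]
The independence of the steps and H\"older's inequality give
\[
\mathcal F_{l,T}(a)^N=\big(\E[Y(a)\,\mathcal F_{k+2n,T_{k+2n}}(a)]\big)^N\le(\E Y(a))^{N-1}\,\E\big[\mathcal F_{k+2n,T_{k+2n}}(a)^N\big].
\]
By the choice of $a^*$, the set $A_k$ is a union of $O(1)$ sets of diameter at most $2^{-k}/2000$, each of order at most $m-1$. The induction hypothesis and $(N-1)/4=6n+2$ therefore yield
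\begin{equation}\label{leg}
\sum_{a\in A_k}\mathcal F_{l,T}(a)^N\lesssim V_k^{-6n-2}\,C_*^{m-1}\,\E D_{k+2n}\lesssim V_k^{-6n-2}\,C_*^{m-1}.
\end{equation}

It remains to sum over $k$. We claim that
\begin{equation}\label{count}
\sharp\{k:V_k\le t\}\lesssim t^{6n+1}\qquad(t\ge1).
\end{equation}
Let $k$ be the largest index in this set, and let $a\in A_k$ attain $V_k$. Let $k'\le k-2$ be another index in the set, and let $a'\in A_{k'}$ attain $V_{k'}$. Then $2^{-k'-1}\le|a-a'|\le2^{-k'+2}$ and $1+Q_{k'}(a')\le t$. By Lemma \ref{lexcl}, $Q_{k'}(a)\gtrsim t^{-6n}$. But the sum of $Q_{k'}(a)$ over these $k'$ is at most $(4n+1)V(a)\lesssim t$. This proves \eqref{count}.

By \eqref{count}, $\sum_kV_k^{-6n-2}\lesssim1$. Summing \eqref{leg} and taking $C_*$ large, we obtain \eqref{ind}. This completes the proof of Lemma \ref{lkey}, and with it the proof of Theorem \ref{t1}.

\section{The Hilbert transform along a unit vector field}\label{s6}
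We prove Corollary \ref{c1}. Constant fields are trivial, so after a dilation we may assume that $\|v\|_{\rm Lip}=1/200$. By symmetry it suffices to estimate $\h^vf$ on $G=\{|v_1|\ge|v_2|\}$.

On $G$ we have $|v_1|\ge2^{-1/2}$, so $u=v_2/v_1$ satisfies $|u(z)-u(z')|\le2|v(z)-v(z')|$. Extend $u$ to a function from $\R^2$ to $[-1,1]$ with Lipschitz constant at most $1/100$. The substitution $t\mapsto t/v_1(z)$ gives, for $z\in G$,
\[
|\h^vf(z)|\le|\h_uf(z)|+2\int_{1/2\le|t|\le1}|f(z-t(1,u(z)))|\,dt.
\]
The corollary now follows from Theorem \ref{t1} and \eqref{single}.

\appendix
\section{}\label{app}
\begin{thm}[{\cite[Corollary 1.4]{DGTZ}}]\label{tDGTZ}
Let $u:\R^2\to[-1,1]$ satisfy \eqref{lip} with $\kappa=1/100$, and let $1<p_1<2$. Suppose that for each Schwartz function $\Psi$ with $\supp\widehat\Psi\subset\pm[1,1.01]$, the operators $f\mapsto\h_u(\Psi_w*_yf)$, where $\Psi_w=w^{-1}\Psi(\cdot/w)$, are bounded on $L^{p_1}$ uniformly in $0<w<1$. Then $\h_u$ is bounded on $L^p$ for $1+\frac1{3-p_1}<p<\infty$. The bound depends only on $p$, $p_1$ and the assumed bounds.
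\end{thm}

For tiles, write $s\le s'$ if $s\subset10s'$ and $\omega_{s'}\subset\omega_s$. This holds whenever $s\cap s'\ne\varnothing$ and $\omega_{s'}\subset\omega_s$. A \emph{tree} is a set $\T$ of tiles with a top tile $s_\T$ such that $s\le s_\T$ for all $s\in\T$. It is a \emph{$1$-tree} if $\omega_{s_\T}\cap\omega_{s,1}=\varnothing$ for all $s\in\T$. Define
\[
\dense(s):=\frac1{|s|}\int_{E\cap u^{-1}(\omega_s)}\frac{dz}{1+|z|_s^{100}},\qquad\ud(s):=\sup_{s'\ge s}\dense(s'),
\]
\[
\ud(\cS):=\sup_{s\in\cS}\ud(s)\lesssim1,\qquad\size(\cS):=\sup_{\text{$1$-trees }\T\subset\cS}\Big(\frac1{|s_\T|}\sum_{s\in\T}|\langle\one_F,\varphi_s\rangle|^2\Big)^{1/2}.
\]
The following tree, size and density lemmas are due to Lacey and Li, and hold for arbitrary measurable $u$. We quote them in the formulation of \cite[Sections 3--5]{B13}.

\begin{lemma}[\cite{LL06,B13}]\label{lLLB}
{\rm(i)} For every tree $\T$, $\Lambda_E(\T)\lesssim\ud(\T)\size(\T)|s_\T|$.

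{\rm(ii)} A finite set of tiles of size at most $\mathsf s$ is the union of a set of size at most $\mathsf s/2$ and of trees $\T$ with $\sum|s_\T|\lesssim\mathsf s^{-2}|F|$.

{\rm(iii)} Pairwise incomparable tiles $R$ with $\dense(R)\ge\delta$ satisfy $\sum|R|\lesssim|E|/\delta$.
\end{lemma}

We use these through the following standard consequences.

\begin{lemma}\label{ltiles}
Let $\cS$ be a finite set of tiles.

{\rm(a)} If $\ud(s)>\delta$ for all $s\in\cS$, then $\cS$ splits into families $\T_R$, indexed by tiles $R$ with $\dense(R)>\delta$ and $\sum|R|\lesssim|E|/\delta$. Each $s\in\T_R$ satisfies $s\subset110R$ and $\omega_R\subset\omega_s$.

{\rm(b)} Every $\T\subset\T_R$ satisfies $\Lambda_E(\T)\lesssim\ud(\T)\size(\T)\,|\bigcup_{s\in\T}I_s|$.

{\rm(c)} For $\mathsf s>0$ we can write $\cS=\cS'\cup\cS''$ with $\Lambda_E(\cS')\lesssim\ud(\cS)|F|/\mathsf s$ and $\size(\cS'')\le\mathsf s$.

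{\rm(d)} $\Lambda_E(\cS)\lesssim(\ud(\cS)|E||F|)^{1/2}$.
\end{lemma}
\begin{proof}
(a) For each $s$ choose $s'\ge s$ with $\dense(s')>\delta$. From these $s'$ select greedily, in order of decreasing length, pairwise incomparable tiles $R$. Each $s'$ satisfies $s'\le R$ for some selected $R$. Now apply Lemma \ref{lLLB}(iii).

(b) For each maximal interval $J$ among the $I_s$, there are $O(1)$ tiles $s'$ that meet $110R$ and have $I_{s'}=J$ and $\omega_{s'}\supset\omega_R$. The set $\T$ is a union of trees with these tops, and Lemma \ref{lLLB}(i) applies.

(c) Iterate Lemma \ref{lLLB}(ii), and apply Lemma \ref{lLLB}(i) to the trees removed.

(d) By (a), (b) and (c), the tiles with $\ud(s)\sim\delta$ contribute $\lesssim\delta|F|/\mathsf s+\mathsf s|E|$. Optimize in $\mathsf s$ and sum over dyadic $\delta$.
\end{proof}

The last lemma is a version of the Lipschitz Kakeya theorem of Lacey and Li \cite{LL10}. We include their covering argument, since we assume only \eqref{lip}.

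\begin{lemma}\label{lLL}
Let $g\ge0$ and $t>0$. The union of the $R_\gamma$, over all $\Theta$-popular segments with $\int_{R_\gamma}g>t|I_\gamma|$, has measure $\lesssim\Theta^3t^{-2}\|g\|_2^2$.
\end{lemma}
\begin{proof}
It suffices to consider finitely many segments from one grid. Go through them in order of decreasing length. Keep $\gamma$ unless $\M^{(2)}(\sum\one_{R_{\gamma'}})\ge10^{-3}$ on all of $R_\gamma$, where the sum runs over the segments already kept. The union then has measure $\lesssim\Sigma:=\sum_{\rm kept}|R_\gamma|$. We show that each kept $\gamma$ satisfies
\begin{equation}\label{pairs}
\sum_{\gamma'\text{ kept later}}|R_\gamma\cap R_{\gamma'}|\lesssim\Theta|R_\gamma|.
\end{equation}
This gives $\|\sum_{\rm kept}\one_{R_\gamma}\|_2^2\lesssim\Theta\Sigma$. Hence $t\Sigma/\Theta\lesssim\|g\|_2(\Theta\Sigma)^{1/2}$, which proves the lemma.

For $\theta\in2^\Z$, let $\mathcal G_\theta$ be the set of $\gamma'$ kept later with $R_{\gamma'}\cap R_\gamma\ne\varnothing$ and $\theta\le|a_{\gamma'}-a_\gamma|<2\theta$. Any later kept $\gamma'$ whose parallelogram meets $R_\gamma$ has $|a_{\gamma'}-a_\gamma||I_{\gamma'}|>100\,\Theta$, since otherwise it would have been discarded. By \eqref{lip} and popularity, for $\gamma'\in\mathcal G_\theta$ the set $\{\theta/2\le U_\gamma\le4\theta\}$ has density at least $1/\Theta$ in $I_{\gamma'}$. So the sets $O_\theta=\bigcup_{\gamma'\in\mathcal G_\theta}I_{\gamma'}$ satisfy $\sum_\theta|O_\theta|\lesssim\Theta|I_\gamma|$. Since $|R_\gamma\cap R_{\gamma'}|\le4\Theta^2/\theta$, the estimate \eqref{pairs} follows from
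\begin{equation}\label{pack}
\sharp\mathcal G_\theta\lesssim\theta|O_\theta|/\Theta.
\end{equation}

For $\gamma'\in\mathcal G_\theta$, let $c(\gamma')$ be the abscissa of a point of $R_\gamma\cap R_{\gamma'}$. Call a grid interval $J$ \emph{crowded} if at least $\theta|J|/\Theta$ segments $\gamma'\in\mathcal G_\theta$ satisfy $c(\gamma')\in J\subset I_{\gamma'}$. The maximal crowded intervals are disjoint, lie in $O_\theta$, contain all the points $c(\gamma')$, and have length greater than $\Theta/(2\theta)$.

Let $J$ be one of them, and consider the $\gamma'$ with $c(\gamma')\in J$. Over $J$, their parallelograms lie in the box $\{x\in J,\ |y-\ell_\gamma(x)|\le8\theta|J|\}$. The first $\lceil\theta|J|/\Theta\rceil$ of them have $I_{\gamma'}\supset J$, and they already make the maximal function at least $1/8$ on this box. So no further one has $I_{\gamma'}\subset J$. The intervals of the further ones thus contain the parent of $J$, which is not crowded, and so there are fewer than $2\theta|J|/\Theta$ of them. Summing over $J$ gives \eqref{pack}.
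\end{proof}

\end{document}
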